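\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathcal{N}}
\def\C{\mathcal{C}}
\def\H{\mathcal{H}}
\def\P{\mathcal{P}}
\def\E{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}

\begin{document}

\title{Line defects at the critical scale with non-abelian topology and anisotropic elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the $\Gamma$-limit, at the logarithmic scale, of three-dimensional Ginzburg--Landau energies whose vacuum manifold has a finite, possibly non-abelian, fundamental group. The elastic density is any convex, coercive and $2$-homogeneous function of the gradient, and no separation of the defects is assumed. The limit is the relaxation of a line tension defined by a capacitary problem on hollow cylinders.

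We then give an explicit formula for the limit of frame-indifferent energies. It covers the Landau--de Gennes models of uniaxial and biaxial nematics with unequal elastic constants.
\end{abstract}

\textbf{\qquad AMS Class:} 49J45, 35Q56, 76A15.

\section{Introduction}

A map which winds around a line of $\R^3$ along a non-contractible loop of a compact manifold spends the same energy, per unit length, in every dyadic shell around the line. If the singularity is smoothed at scale $\e$, the total is of order $|\log\e|$. We study this logarithmic term for the functionals
\[
E_\e(u):=\int_\Omega f(u,\nabla u)+\frac1{\e^2}W(u)\,dx,\qquad u\in W^{1,2}(\Omega;\R^\nu),
\]
where $\Omega\subset\R^3$ is a bounded convex open set containing $0$. The functions $f$ and $W$ are continuous and non-negative, and satisfy:

\smallbreak
(P1) (vacuum manifold) $\liminf_{|z|\to\infty}W(z)>0$, and $\N:=\{W=0\}$ is a smooth closed connected submanifold with finite fundamental group $G$;

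\smallbreak
(P2) (convexity and homogeneity) $f(z,\cdot)$ is convex and $f(z,t\xi)=t^2f(z,\xi)$ for $t>0$;

\smallbreak
(P3) (growth) $\alpha|\xi|^2\le f(z,\xi)\le\beta|\xi|^2$ for some $0<\alpha\le\beta$.

\medbreak
For $f=\frac12|\xi|^2$, the $\Gamma$-limit of $E_\e/|\log\e|$ was found for the circle by Jerrard and Soner \cite{JS} and by Alberti, Baldo and Orlandi \cite{ABO}. Canevari and Orlandi \cite{CO} extended it to manifolds with abelian fundamental group, using flat chains with coefficients in that group. Two features of liquid crystals fall outside this theory.

The first is that $G$ need not be abelian: for biaxial nematics it is the quaternion group \cite{Me}. The defects then do not form a chain. The planar problem is treated in \cite{MRVS}. In higher dimension, the works \cite{BVV,CFW1,CFW2}, which follow the study of the uniaxial case in \cite{Ca}, describe minimizers of isotropic energies.

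The second is that the elastic constants are unequal. The known sharp lower bounds are obtained by slicing, which is not adapted to a general $f$. The same obstacle is pointed out in \cite{CGMa} for dislocations, where, as in \cite{CGO}, hollow cylinders are used under a separation assumption on the lines. Minimizers of anisotropic energies are studied in \cite{CL} in the regime of bounded energy, where no line defect appears.

To our knowledge, the $\Gamma$-limit in dimension three was not known in the presence of either feature. We treat both at once.

\medbreak
We identify free homotopy classes of loops in $\N$ with conjugacy classes $\sigma$ of $G$. For $\tau\in S^2$, let $\rho$ be the distance from the axis $\R\tau$, and put
\begin{gather}
\C_R(\tau):=\{x:1<\rho(x)<R,\ |x\cdot\tau|<R^2/2\},\notag\\
m_R(\sigma,\tau):=\inf\Bigl\{\int_{\C_R(\tau)}f(u,\nabla u)\,dx: u\in W^{1,2}(\C_R(\tau);\N)\text{ has class }\sigma\text{ around the axis}\Bigr\},\notag\\
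\psi(\sigma,\tau):=\lim_{R\to\infty}\frac{m_R(\sigma,\tau)}{R^2\log R}.\label{psi}
\end{gather}
A \emph{polyhedral configuration} $T=(S,v)$ consists of a finite union $S$ of closed segments and points, and of a continuous map $v:U\setminus S\to\N$, where $U$ is a neighbourhood of $\overline\Omega$. Its line tension is
\[
\Psi(T):=\int_{S\cap\overline\Omega}\psi(\sigma,\tau)\,d\H^1,
\]
where $\tau$ orients $S$ and $\sigma$ is the class of $v$ on small circles around $S$, positively oriented with respect to $\tau$.

In the absence of a chain, we record the defects through the homotopy classes that they induce on graphs. Fix $\theta>0$ such that the nearest-point projection $\Pi$ onto $\N$ is smooth on the closed $\theta$-neighbourhood of $\N$. Let $K$ be a finite graph drawn with straight edges. If $u$ is continuous and $\dist(u,\N)<\theta$ on $K$, we let $[u]_K$ be the homotopy class of $\Pi\circ u$ on the abstract graph; otherwise we set $[u]_K:=*$. For $x\in\Omega^n$, let $K(x)$ be the complete graph with vertices $x_1,\dots,x_n$, and put
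\[
h^u_n(x):=[u]_{K(x)},\qquad h^T_n(x):=[v]_{K(x)}.
\]
For each $n$, these functions take values in a fixed finite set. On the space of all sequences $h=(h_n)_{n\ge3}$ of measurable functions with values in these sets, we use the complete metric
\[
d(h,h'):=\sum_{n\ge3}2^{-n}|\Omega|^{-n}\,|\{h_n\ne h_n'\}|.
\]

Our first result, Theorem \ref{main}, states that $E_\e/|\log\e|$ is equi-coercive and $\Gamma$-converges to
\begin{equation}\label{F0}
F_0(h):=\inf\bigl\{\liminf_i\Psi(T_i):d(h^{T_i},h)\to0\bigr\}.
\end{equation}

The method comes from Brusca's analysis \cite{Br} of the $d$-capacity of a small ball in a periodic medium. There, the range of scales is divided into annuli with a large fixed ratio of radii. Each annulus is compared, by scaling invariance, with one fixed minimum problem, and De Giorgi's averaging over dyadic shells changes boundary values at a negligible cost. Lower bounds can thus be added, and minimizers can be stacked.

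Our hollow cylinders play the role of those annuli. The new difficulty is that their axes have to be extracted, at every scale, from an arbitrary map. To do so we count the dyadic squares on whose boundary the map is not contractible. This count is monotone in the scale whether or not $G$ is abelian. Where it is nearly constant, the defects are forced to form a few monotone arcs. The selection of scales through a monotone quantity was used by Conti, Garroni and M\"uller \cite{CGMu} for dislocations in a slip plane. The passage to a dual grid is borrowed from \cite{ABO}, and the flatness of an arc at most scales is an elementary case of Jones's estimate \cite{Jo}.

\medbreak
The second result, Theorem \ref{frame}, removes the relaxation from \eqref{F0} when $f$ is frame-indifferent. In that case $F_0$ is an explicit integral over small triangles, in the spirit of the formula of Bourgain, Brezis and Mironescu \cite{BBM}, and on polyhedral configurations it is a weighted length. We do not treat infinite fundamental groups, higher dimensions or boundary conditions.

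\subsection{Preliminaries}

Constants $C,c$ depend only on $f$, $W$ and $\Omega$, and subscripts indicate further dependencies. We write $E_\e(u,A)$ for the energy in $A$. Sobolev maps are precisely represented, so that they are absolutely continuous on almost every translate of a graph. The universal cover $\tilde\N$ is compact, and we embed it in a Euclidean space. We use the following known results.

\smallbreak
(A) \emph{Lifting} \cite{BC}. A $W^{1,2}$ map from a box to $\N$ has a $W^{1,2}$ lifting to $\tilde\N$, unique up to the action of $G$. Hence a map on a hollow cylinder has a lifting such that $\tilde u(\varphi+2\pi)=g\tilde u(\varphi)$, where $\varphi$ is the polar angle and $g\in G$. The \emph{class} of $u$ is that of $g$. It is the class of $u$ on almost every translate of a polygon that lies in the cylinder and winds once positively around the axis.

\smallbreak
(B) \emph{Projection} \cite[Lemma 6.1 and proof of Theorem 6.2]{HL}. Let $z$ be a $W^{1,2}$ map from a bounded open set to the convex hull of $\tilde\N$, and let $D:=\{z\notin\tilde\N\}$. Then there is a $\tilde\N$-valued $W^{1,2}$ map $z'$, equal to $z$ a.e.\ outside $D$, with $\int_D|\nabla z'|^2\le C\int_D|\nabla z|^2$.

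\smallbreak
(C) \emph{Compactness and semicontinuity} \cite[Theorems 4.7, 4.8, 5.8]{AFP}. Consider a uniformly bounded sequence of $SBV$ maps, with approximate gradients bounded in $L^2$ and jump sets of vanishing area. A subsequence converges in $L^2$ to a $W^{1,2}$ map, and its approximate gradients converge weakly. Moreover, $\int f(z,\xi)\,dx$ is sequentially lower semicontinuous under strong $L^1$ convergence of $z$ and weak $L^1$ convergence of $\xi$.

\smallbreak
(D) \emph{Growing discs} \cite{Je,Sa}. Finitely many closed discs with total radius $r_0$ can be covered by families of disjoint closed discs, indexed by $t\ge0$, with increasing unions and total radius at most $e^tr_0$. Each disc contains an initial one. Except at finitely many merging times, the discs keep their centres and their radii grow like $e^t$.

\smallbreak
We also use two elementary facts. By the area formula, a Lipschitz surface $\Sigma$ and a finite union of segments $\Gamma$ satisfy
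\begin{equation}\label{area}
|\{y\in\R^3:(\Sigma+y)\cap\Gamma\ne\emptyset\}|\le\H^2(\Sigma)\,\H^1(\Gamma).
\end{equation}
Moreover, a homotopy of graphs in $\R^3$ can be perturbed so as to avoid finitely many points. Isolated singularities of $v$ therefore play no role when comparing the classes $[v]_K$.

We now justify \eqref{psi}. The next two lemmas are the manifold-valued counterparts of Lemmas 2.2 and 1.1 of \cite{Br}.

\begin{lemma}\label{mod}
Let $R$ be large, and let $v\in W^{1,2}(\C_R(\tau);\N)$ have class $\sigma$ and satisfy $|\nabla v|\le A/\rho$. Then there is $w\in W^{1,2}(\C_R(\tau);\N)$, equal to $v$ near the boundary, such that
\[
\int_{\C_R(\tau)}f(w,\nabla w)\,dx\le m_R(\sigma,\tau)+C_AR^2\sqrt{\log R}.
\]
\end{lemma}

\begin{proof}
Let $\len(\sigma)$ be the length of a shortest loop in $\sigma$. Testing with this loop as a function of $\varphi$, and using the Cauchy--Schwarz inequality on circles, we get
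\begin{equation}\label{bounds}
\frac\alpha{2\pi}\len(\sigma)^2\le\frac{m_R(\sigma,\tau)}{R^2\log R}\le\frac\beta{2\pi}\len(\sigma)^2.
\end{equation}
Take a competitor $u$ with energy at most $m_R+1$. For $1\le l\le\sqrt{\log R}$, let $D_l$ be the union of the sets
\[
\{2^l<\rho<2^{l+1}\},\qquad\{2^{-l-1}R<\rho<2^{-l}R\},\qquad\{lR<R^2/2-|x\cdot\tau|<(l+1)R\}
\]
in the cylinder. No point belongs to more than two of the $D_l$, so $\int_{D_l}|\nabla u|^2\le CR^2\sqrt{\log R}$ for some $l$. Let $\chi$ be a product of a radial and an axial cut-off which vanishes near the boundary and rises to $1$ across $D_l$. Then $|\nabla\chi|\le C/\rho$ and $\int_{\{\chi<1\}}\rho^{-2}\le CR^2\sqrt{\log R}$.

Choose liftings $\tilde u,\tilde v$ with the same $g$, and put $z:=\chi\tilde u+(1-\chi)\tilde v$. Let $w_1$ be the projection (B) of $z$ on $\{|\varphi|<2\}$. On $\{0<\varphi<2\pi\}$ put
\[
z_2:=\chi_1w_1+\chi_2\,gw_1(\varphi-2\pi)+(1-\chi_1-\chi_2)z.
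\]
Here $\chi_1,\chi_2$ are cut-offs in $\varphi$, equal to $1$ near $0$ and near $2\pi$ respectively, and vanishing at distance $1$ from these values. Let $w_2$ be the projection of $z_2$.

We have $w_2=w_1$ near $\varphi=0$ and $w_2=gw_1(\varphi-2\pi)$ near $\varphi=2\pi$. Thus $w_2$ descends to a map $w\in W^{1,2}(\C_R(\tau);\N)$. This map equals $u$ where $\chi=1$ and $v$ where $\chi=0$. Since $\tilde\N$ is bounded, (B) gives
\[
\int_{\{0<\chi<1\}}|\nabla w|^2\le C_A\int_{\{0<\chi<1\}}\bigl(|\nabla u|^2+\rho^{-2}\bigr),
\]
and the estimate follows.
\end{proof}

\begin{lemma}\label{fill}
The limit \eqref{psi} exists, and for all large $R$ and all $\sigma,\tau$
\begin{equation}\label{unif}
\psi(\sigma,\tau)\le\frac{m_R(\sigma,\tau)}{R^2\log R}+\frac C{\sqrt{\log R}}.
\end{equation}
Moreover, let $D=\{r_1<\rho<r_2,\ 0<x\cdot\tau<\lambda\}$ with $r_2\le\lambda$, and let $v:D\to\N$ have class $\sigma$ and satisfy $|\nabla v|\le A/\rho$. Then there is $w\in W^{1,2}(D;\N)$, equal to $v$ near $\partial D$, with
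\begin{equation}\label{stack}
\int_Df(w,\nabla w)\,dx\le\lambda\log\frac{r_2}{r_1}\Bigl(\frac{m_R(\sigma,\tau)}{R^2\log R}+\frac{C_A}{\sqrt{\log R}}\Bigr)+C_{A,R}\lambda.
\end{equation}
\end{lemma}

\begin{proof}
In each shell $\{r_1R^k<\rho<r_1R^{k+1}\}$ with $r_1R^{k+1}\le r_2$, stack as many translates of $r_1R^k\C_R(\tau)$ as fit. Apply Lemma \ref{mod} in each of them. By (P2), a shell costs at most $R^{-2}m_R+C_A\sqrt{\log R}$ per unit length.

Elsewhere keep $w=v$. The uncovered part of the $k$-th shell has length at most $r_1R^{k+2}$, so these parts cost at most $C_{A,R}r_2$ in total. The last incomplete shell costs at most $C_A\lambda\log R$. This proves \eqref{stack}.

Now take for $D$ a translate of $\C_{R'}(\tau)$, and for $v$ a shortest loop. Then \eqref{stack} bounds $\limsup_{R'}m_{R'}/(R'^2\log R')$ by the right-hand side of \eqref{unif}. Taking the lower limit in $R$ shows that the limit exists.
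\end{proof}

In particular $\psi$ is bounded, it vanishes exactly on the trivial class, and $\psi(\sigma^{-1},-\tau)=\psi(\sigma,\tau)$.

\section{Asymptotic analysis of the energies}

\begin{theorem}\label{main}
Assume {\rm(P1)--(P3)}, and let $\e\to0$ along a sequence.

\emph{(i)} If $E_\e(u_\e)\le\Lambda|\log\e|$ for some $\Lambda$, then a subsequence of $h^{u_\e}$ converges.

\emph{(ii)} If $h^{u_\e}\to h$, then $\liminf_\e E_\e(u_\e)/|\log\e|\ge F_0(h)$.

\emph{(iii)} If $F_0(h)<\infty$, there are $u_\e$ such that $h^{u_\e}\to h$ and $E_\e(u_\e)/|\log\e|\to F_0(h)$.
\end{theorem}

We begin with three lemmas. The first shows that the cylinder problem is stable under the removal of small balls. This will allow us to set aside the energy stored at finer scales.

\begin{lemma}\label{stable}
For every large $R$ there is $\delta_R>0$ with the following property. Let $\e\le\delta_R$, let $u\in W^{1,2}(\C_R(\tau);\R^\nu)$, and let $V$ be a finite union of closed balls whose squared radii sum to at most $\delta_R$. Let $\square$ be a square of side at most $R$. Suppose that, for all $y$ in a set of measure at least $1$, the loop $\partial\square+y$ lies in $\C_R(\tau)$, winds once positively around the axis, and satisfies $[u]_{\partial\square+y}=\sigma$. Then
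\[
E_\e(u,\C_R(\tau)\setminus V)\ge m_R(\sigma,\tau)-1.
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $u_i,V_i,\square_i,\tau_i$ with $\delta_i\to0$, with $\sigma$ fixed, and with $\tau_i\to\tau$. Rotate them onto $\C:=\C_R(\tau)$ by rotations $O_i\to\mathrm{Id}$. This replaces $f(z,\xi)$ by $f(z,\xi O_i)$. Rotating a competitor shows that $\limsup_im_R(\sigma,\tau_i)\le m_R(\sigma,\tau)$.

Fix a closed ball $Z$ containing the $2\theta$-neighbourhood of $\N$. Let $\bar u_i$ be the projection of $u_i$ onto $Z$ in $\C\setminus V_i$, and let $\bar u_i=0$ in $V_i$. By (C) and (P1), a subsequence converges in $L^2$ to some $u\in W^{1,2}(\C;\N)$. The sets $A_i:=\{u_i\in Z\}\setminus V_i$ satisfy $|\C\setminus A_i|\to0$, so $\chi_{A_i}\nabla u_iO_i\rightharpoonup\nabla u$. By (C) and $f(\cdot,0)=0$,
\[
\int_\C f(u,\nabla u)\le\liminf_i\int_{A_i}f(u_i,\nabla u_iO_i)\le m_R(\sigma,\tau)-1.
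\]

It remains to check that $u$ has class $\sigma$, which gives a contradiction. The set of $y$ for which $\partial\square_i+y$ meets $V_i$ has vanishing measure. By Fubini's theorem we may therefore choose loops as in the hypothesis that avoid $V_i$ and have three further properties: $u$ has its own class on them, $u_i$ and $u$ are bounded in $W^{1,2}$ on them, and $u_i-u\to0$ in $L^2$ on them. On these loops $u_i-u\to0$ uniformly, so the two classes coincide.
\end{proof}

From now on we fix $\Lambda\ge1$ and $\gamma,\eta\in(0,1/2]$. We put $\omega:=(1-\eta)\Omega$ and choose open sets $\omega\Subset\omega'\Subset\omega''\Subset\Omega$. We also fix $j_0\ge0$ such that each of these sets contains the $100\cdot2^{-j_0}$-neighbourhood of the previous one. The parameter $\e$ is small, depending on these data, and $u$ satisfies $E_\e(u)\le\Lambda|\log\e|$.

A \emph{mesh} is a number $s=2^{-j}\ge\e^{1-\gamma}$ with $j\ge j_0$. A triangle or a square $\Delta$ is \emph{charged} if $[u]_{\partial\Delta}$ is either $*$ or a non-trivial class.

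\begin{lemma}\label{charged}
Let $s$ be a mesh and let $\Delta$ be a square or a possibly degenerate triangle, of diameter at most $10s$. Then
\[
|\{y:\Delta+y\subset\omega''\text{ and }\Delta+y\text{ is charged}\}|\le Ls^2,\qquad\text{where }L:=C\Lambda/\gamma\ge1.
\]
\end{lemma}

\begin{proof}
Let $w$ be a standard mollification of $u$ at scale $\e$. On a segment of length at least $\e$ we have
\[
\sup|u-w|^2\le C\int\bigl(\e^{-1}|u-w|^2+\e|\nabla(u-w)|^2\bigr)d\H^1.
\]
Since $\|u-w\|_{L^2}\le C\e\|\nabla u\|_{L^2}$, it follows that $|u-w|\le\theta/2$ on $\partial\Delta+y$, except for a set of $y$ of measure at most $Cs\e\Lambda|\log\e|$.

Suppose that $x\in\omega''$ and $\dist(w(x),\N)\ge\theta/2$. Then $E_\e(u,B(x,\e))\ge c\e$. Indeed, if the gradient term is smaller than this, Poincar\'e's inequality gives $\dist(u,\N)\ge\theta/4$ on half of the ball, and (P1) applies. By Vitali's lemma, all such points are covered by at most $C\Lambda|\log\e|/\e$ balls of radius $3\e$.

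Put $\varrho:=\e^{1-\gamma/2}$. We discard the $y$ for which $\Delta+y$ meets more than $|\log\e|$ of these balls. They have measure at most $C\Lambda s^2$. We also discard the $y$ for which a ball meets the planar $\varrho$-neighbourhood of $\partial\Delta+y$. They have measure at most $C\Lambda|\log\e|s\varrho$. The total measure discarded so far is at most $C\Lambda s^2$.

For the remaining $y$, the maps $u$ and $w$ have the same class on $\partial\Delta+y$, and it is not $*$. The balls cut $\Delta+y$ in discs of total radius at most $3\e|\log\e|$. Grow these discs by (D) up to the time $t=\gamma|\log\e|/3$. Their total radius stays below $\varrho/2$, so they remain inside $\Delta+y$.

If the class is non-trivial, then at each time $\Pi\circ w$ is non-contractible on the boundary of at least one disc. On that circle, of radius $r$, we have $\int|\nabla w|^2d\H^1\ge c/r$. Integrating in $t$ yields
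\[
\int_{\Delta+y}|\nabla w|^2\,d\H^2\ge c\gamma|\log\e|.
\]
By Fubini's theorem, this occurs on a set of $y$ of measure at most $C\Lambda s^2/\gamma$.
\end{proof}

Let $a$ be uniformly distributed in $[0,1)^3$, and let $\E$ denote the expectation in $a$. For a mesh $s$, consider the cubes of the grid $a+s\Z^3$ that are contained in $\omega''$. We define a \emph{grid map} $v$ on their union as follows.

On the vertices and edges on which $\dist(u,\N)<\theta$, we put $v=\Pi\circ u$. We extend $v$ continuously to the rest of the $1$-skeleton. Only finitely many homotopy classes are involved, so this choice can be made measurably in $a$. We then extend $v$ continuously to the faces on whose boundary it is contractible, and radially to the other faces, which we call \emph{non-trivial}. Finally we extend it radially to the cubes.

The map $v$ is continuous outside the centres of the cubes and the graph $\Gamma$ that joins the centre of each non-trivial face to the centres of the adjacent cubes. Non-trivial faces are charged, so Lemma \ref{charged} gives
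\begin{equation}\label{length}
\E\,\#\{\text{charged faces in }\omega''\}\le3L/s,\qquad\E\,\H^1(\Gamma)\le3L.
\end{equation}

\begin{lemma}\label{grid}
If $K$ has $n$ edges and total length $\lambda$, then
\[
\E\,|\{y:K+y\subset\omega',\ [u]_{K+y}\ne[v]_{K+y}\}|\le CLs(\lambda+ns).
\]
\end{lemma}

\begin{proof}
Subdivide $K$ into $n'\le n+\lambda/s$ edges of length at most $s$. Write $y=y_0+a+z$, with $y_0\in[0,s)^3$ and $z\in s\Z^3$. For fixed $y_0$, move each vertex of $K+y_0$ to a nearest point of $s\Z^3$, and each edge to a shortest lattice path. We obtain a graph $K'$, homotopic to $K+y_0$ through at most $Cn'$ triangles of diameter at most $10s$.

Suppose that no translate of these triangles by $a+z$ is charged. Then $[u]_{K+y}=[u]_{K'+a+z}=[v]_{K'+a+z}$. By Lemma \ref{charged}, the expected number of exceptional $z$ is at most $Cn'L/s$. Integrating in $y_0$ gives an expected measure of at most $Cn'Ls^2$.

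Finally, $[v]_{K'+a+z}=[v]_{K+y}$ unless $K+y$ comes within distance $10s$ of $\Gamma$. By \eqref{length}, the expected measure of such $y$ is again at most $Cn'Ls^2$.
\end{proof}

\subsection{Reduction to straight defects}

Let $R=2^M$ be large, and let $N$ be a perfect square with $2^{\sqrt N}\ge R^4$. Let $B\ge1$ be such that $2^{-j_0-BN}$ is a mesh. We divide the scales into $B$ \emph{bands}, indexed by $j=j_0+bN$ with $0\le b<B$. In each band we put
\[
\ell:=2^{-j},\qquad s:=2^{-j-N},
\]
and we let $v$ and $\Gamma$ be the grid map and the graph of mesh $s$. Cubes of side $\ell$ are called \emph{coarse}, and cubes, faces and planes of mesh $s$ are called \emph{fine}.

Each band contains the \emph{blocks} $r=2^{-k}$, where $k-j$ is a multiple of $M+4$ lying in $[\sqrt N,N-\sqrt N]$. We denote by $\langle\cdot\rangle$ the average over $a$, over the bands and over the blocks.

To an arc $I\subset\Gamma$ from $p_I$ to $q_I$ we associate its chord, with midpoint $o_I$ and direction $\tau_I$, and the cylinder
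\[
\C_I:=o_I+\lambda_IR^{-2}\C_R(\tau_I),\qquad\lambda_I:=(1-R^{-1/2})|q_I-p_I|.
\]
We let $\square_I$ be the coordinate square of side $t:=r/(8R)$, centred at $0$ and orthogonal to an axis $e_i$ with $|\tau_I\cdot e_i|\ge1/\sqrt3$.

\begin{proposition}\label{straight}
For a.e.\ $a$ and for every block $r$, there are a polyhedral configuration $T$ and a family $\P$ of non-overlapping arcs of $\Gamma$, each of length $r$ and with $\lambda_I\ge r/2$, such that the following hold.

\emph{(i)} The cylinders $\C_I$ of all the blocks of a band are pairwise disjoint and lie in $\omega'$. The convex hulls of the cylinders of one block are at mutual distance at least $r/R$.

\emph{(ii)} The map $v$ has the same class $\sigma_I$ on all loops of $\C_I$ that avoid its singular points and wind once positively around the axis. For $y\in B(o_I,t/10)$, the loop $\partial\square_I+y$ lies in $\C_I$ and winds once around the axis.

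\emph{(iii)} In $\overline\Omega$, the segments of $T$ are contained in the dilation by $(1-\eta)^{-1}$ of the union of the chords, which carry the classes $\sigma_I$, and of a remainder. The length $e$ of the remainder satisfies
\[
\langle e\rangle\le C_RL\bigl(N^{-1}+2^{3N}B^{-1}\bigr).
\]

\emph{(iv)} $\langle d(h^T,h^u)\rangle\le\varpi(L\eta+L2^{-\sqrt N})$, where $\varpi$ depends only on $\Omega$ and $\varpi(0^+)=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a monotone count.} The grid of mesh $2^{-k}$ divides each plane $\{x_i=\zeta\}$ into squares. Consider those lying in a square of mesh $2^{-j_0}$ contained in $\omega''$, and let $n^i_k(\zeta)$ be the number of them that are charged. If the four children of a square are not charged, neither is the square. Hence $n_k^i(\zeta)$ is non-decreasing in $k$. By Lemma \ref{charged},
\[
\Phi_k:=\sum_{i=1}^3\E\int_\R n_k^i(\zeta)\,d\zeta\le3L.
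\]
Since $n_k^i$ does not depend on $a_i$, we also have $\Phi_k=\sum_i\E\bigl[s\sum_{\zeta\in a_i+s\Z}n_k^i(\zeta)\bigr]$.

We consider only the coarse cubes that meet $\overline\omega$. Such a cube is \emph{simple} if each of its sections by a fine plane, including its own faces, contains at most one charged fine face. A section that violates this condition contributes at least $1$ to $n^i_{j+N}-n^i_j$, and it belongs to at most two cubes. So the expected number of non-simple cubes is at most $2(\Phi_{j+N}-\Phi_j)/s$.

Each coarse cube contains a length at most $C2^{3N}s$ of $\Gamma$. The differences $\Phi_{j+N}-\Phi_j$ telescope over the bands. The average length of $\Gamma$ in non-simple cubes is thus at most $C2^{3N}L/B$.

\smallbreak
\emph{Step 2: monotone arcs.} No fine cube has exactly one non-trivial face, because the boundary of that face bounds the union of the other five. If a fine cube has exactly two, they carry the same class when they are oriented along $\Gamma$.

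In a simple cube $Q$, the graph $\Gamma$ crosses each fine plane at most once. Therefore $\Gamma\cap Q$ has no cycles and has at most six leaves, all on $\partial Q$. It is the union of at most nine arcs, which meet only at branch points. Each arc has a constant class and is monotone in every coordinate. In particular, an arc has length at most $3\ell$, and each of its sub-arcs is at most $\sqrt3$ times as long as its chord.

If $\Gamma\cap Q\ne\emptyset$, some face of $Q$ contains exactly one non-trivial fine face. Then $v$ is not contractible on the boundary of that face of $Q$, which is therefore charged. By \eqref{length} with mesh $\ell$, the expected number of such cubes $Q$ is at most $6L/\ell$.

\smallbreak
\emph{Step 3: choice of $\P$.} Parametrize each arc by arclength, starting from its first face centre, and cut it into consecutive pieces of length $r$. The endpoints of the pieces are centres of fine faces. We let $\P$ consist of the pieces $I$ that are

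$\bullet$ \emph{isolated}: at distance more than $5r$ from $\partial Q$ and from the other arcs of $Q$;

$\bullet$ \emph{flat}: the parametrization of $I$ is within $R^{-3}r$ of the affine one of its chord.

\noindent The remainder is the rest of $\Gamma$ in the coarse cubes that meet $\overline\omega$. We estimate its length in the simple cubes.

Suppose that two points $x,x'$ of an arc are both within $5r$ of a second arc. Then $|x_i-x_i'|\le11r$ for each $i$, since otherwise some fine plane would be crossed by both arcs. Hence the pieces close to another arc, together with the leftover ends, have length at most $Cr$ in each cube. Their expected total length is at most $CLr/\ell$.

The charged fine faces depend only on $a$ modulo $s$. Conditionally on this value, the coarse grid is uniformly distributed among its $2^{3N}$ possible positions. By \eqref{length}, the pieces within $5r$ of $\partial Q$ also have expected total length at most $CLr/\ell$. Recall that $r/\ell\le2^{-\sqrt N}$.

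For flatness, extend the parametrization $g$ of an arc to $[0,4\ell]$ by a constant. Let $g_k$ be its piecewise affine interpolation with step $2^{-k}$. The increments $\dot g_{k+1}-\dot g_k$ are orthogonal in $L^2$, and $\|\dot g\|_{L^2}^2\le4\ell$. Put $k':=k+3M+1$, so that $|g-g_{k'}|\le R^{-3}r/2$. On a non-flat piece we have $\int_I|\dot g_{k'}-\dot g_k|\ge R^{-3}r/2$, and so
\[
r\le4R^6\int_I|\dot g_{k'}-\dot g_k|^2.
\]
Summing over the pieces and over the blocks of the band gives at most $C_R\ell$ for each arc. A band has at least $N/C_R$ blocks, so the average length of the non-flat pieces is at most $C_RL/N$. Together with Step 1, this proves the estimate in (iii).

\smallbreak
\emph{Step 4: the cylinders.} Let $I\in\P$, and let $x$ be in the convex hull of $\C_I$. By flatness, $x$ is within $2r/R$ of a point of $I$ whose arclength distance from both endpoints is at least $rR^{-1/2}/2$. By isolation and by the comparison of arcs with chords, $\dist(x,\Gamma\setminus I)\ge crR^{-1/2}$ for large $R$. This gives the separation of the convex hulls. Moreover,
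\[
\frac r{4R^2}\le\dist(x,\Gamma)\le\frac{2r}R\qquad\text{for }x\in\C_I.
\]
Consecutive blocks differ by the factor $16R$, so these ranges are disjoint within a band. This proves (i).

The cylinder $\C_I$ does not meet $\Gamma$, so $v$ has a well-defined class $\sigma_I$ on it. For $y\in B(o_I,t/10)$, the axis crosses $\square_I+y$, and the distance of $\partial\square_I+y$ from the axis lies between $t/6$ and $t$. The inner radius of $\C_I$ is at most $8t/R$ and the outer one is at least $4t$. This proves (ii).

For a.e.\ such $y$, the square $\square_I+y$ meets $\Gamma$ in exactly one point, because $I$ is monotone and flat. Hence $\sigma_I$ is the class carried by $I$.

\smallbreak
\emph{Step 5: straightening.} Let $D_I$ be the smallest box containing the fine cubes crossed by $I$. By monotonicity and isolation, these boxes have disjoint interiors and $\Gamma\cap D_I=I$. The points $p_I,q_I$ lie in the interiors of two different faces of $D_I$, so $o_I$ is an interior point.

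Replace $v$ in $D_I$ by the radial extension from $o_I$ of its boundary values. The singular set in $D_I$ becomes the chord, with class $\sigma_I$. Call $v'$ the resulting map. We let $T$ be given by $x\mapsto v'((1-\eta)x)$, so that (iii) holds.

To prove (iv), consider the translates in $\omega$ of a complete graph on $n$ points of $\Omega$. We estimate the expected measure of those on which the class changes at each stage.

From $u$ to $v$, it is at most $C_nLs$ by Lemma \ref{grid}. From $v$ to $v'$, it is at most $C_nLr$, since there are at most $\H^1(\Gamma)/r$ boxes, each of diameter at most $2r$. From $v'$ to $T$, it is at most $C_nL\eta$ by \eqref{area}, since the singular segments sweep an area at most $C\eta\H^1(\Gamma)$ during the dilation.

Integrating over the shape of the graph, and using $|\Omega^n\setminus\omega^n|\le C_n\eta$, we obtain (iv) with $\varpi(z):=\sum_n2^{-n}\min\{1,C_nz\}$.
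\end{proof}

\subsection{Lower bound}

We prove Theorem \ref{main}(ii). We may assume that $E_\e(u_\e)\le\Lambda|\log\e|$. Apply Proposition \ref{straight} to $u=u_\e$, with $B$ as large as possible. Then $B\to\infty$ as $\e\to0$. The total number $n_\e$ of blocks satisfies
\begin{equation}\label{count}
\liminf_{N\to\infty}\,\liminf_{\e\to0}\frac{n_\e\log R}{|\log\e|}\ge(1-\gamma)\frac M{M+4}.
\end{equation}

Fix a band. Let $V$ be the union of the closed balls $\overline B(o_{I'},r')$ over the arcs $I'$ of all the blocks $r'$ of the finer bands. These balls contain the cylinders $\C_{I'}$. Consequently the sets $\C_I\setminus V$, taken over all bands and blocks, are pairwise disjoint. The balls have radii at most $s$. By \eqref{length}, the expected sum of their squared radii is at most $3L\sum r'\le CLs$, the last sum being over the finer blocks.

Call $I\in\P$ \emph{regular} if both of the following conditions hold.

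$\bullet$ The squared radii of the balls that meet $\C_I$ sum to at most $\delta_R\lambda_I^2R^{-4}$.

$\bullet$ We have $[u]_{\partial\square_I+y}=[v]_{\partial\square_I+y}$ for at least half of the $y\in B(o_I,t/10)$.

\noindent Each ball meets at most one cylinder of the block. So the expected number of arcs that violate the first condition is at most $C_RLs/r^2$. For the second condition, apply Lemma \ref{grid} to the three coordinate squares of side $t$. The expected number of arcs that violate it is at most $CLst/t^3$. The irregular arcs therefore have expected total length at most $C_RLs/r\le C_RL2^{-\sqrt N}$.

Let $I$ be regular, and rescale $\C_I$ to $\C_R(\tau_I)$. The parameter $\e$ becomes $\e R^2/\lambda_I\le2R^2\e^\gamma$, so Lemma \ref{stable} applies for small $\e$. Using also \eqref{unif}, we get
\[
E_\e(u,\C_I\setminus V)\ge\frac{\lambda_I}{R^2}\bigl(m_R(\sigma_I,\tau_I)-1\bigr)\ge\log R\,\Bigl(|q_I-p_I|\,\psi(\sigma_I,\tau_I)-\frac{Cr}{\sqrt{\log R}}\Bigr).
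\]
Sum over the regular arcs of all blocks and take the expectation. By Proposition \ref{straight}(iii) and the boundedness of $\psi$,
\begin{equation}\label{sum}
(1-\eta)\langle\Psi(T)\rangle\le\frac{E_\e(u_\e)}{n_\e\log R}+\frac{CL}{\sqrt{\log R}}+C_RL\Bigl(\frac1N+\frac{2^{3N}}B\Bigr).
\end{equation}

For $\kappa>0$ put $F^\kappa(h):=\inf_{T'}\{\Psi(T')+\kappa\,d(h^{T'},h)\}$, where $T'$ ranges over all polyhedral configurations. Then $F_0=\sup_\kappa F^\kappa$. By Proposition \ref{straight}(iv),
\[
F^\kappa(h)\le\langle\Psi(T)\rangle+\kappa\,\varpi(L\eta+L2^{-\sqrt N})+\kappa\,d(h^{u_\e},h).
\]
Insert \eqref{sum} and \eqref{count}. Then let $\e\to0$, $N\to\infty$, $R\to\infty$, $\eta\to0$, $\gamma\to0$ and $\kappa\to\infty$, in this order. Since $L$ depends only on $\Lambda$ and $\gamma$, the lower bound follows.

\subsection{Construction of optimal sequences}

Let $T=(S,v)$ be a polyhedral configuration. We construct $u_\e$ such that
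\begin{equation}\label{upper}
h^{u_\e}\to h^T,\qquad\limsup_{\e\to0}\frac{E_\e(u_\e)}{|\log\e|}\le\Psi(T).
\end{equation}

We first regularize $v$. Triangulate a compact polyhedral neighbourhood $X\subset U$ of $\overline\Omega$ so that $S\cap X$ is a full subcomplex. Normalizing the barycentric coordinates of the vertices outside $S$ gives a deformation retraction of $X\setminus S$ onto a compact subcomplex. Its gradient is at most $C_T/\dist(\cdot,S)$. Compose it with a Lipschitz approximation of $v$ on that subcomplex. Without changing $h^T$ or $\Psi(T)$, we may thus assume that $|\nabla v|\le C_T/\dist(\cdot,S)$ in $X$.

Subdivide $S$ so that its segments and points meet only at endpoints, and fix a small $\delta>0$. From each segment select the points that are at distance at least $\delta$ from its endpoints and at most $\delta$ from $\overline\Omega$. They form a sub-segment.

Around these sub-segments consider the hollow cylinders with radii $r_1=\e$ and $r_2=1/|\log\e|$. For small $\e$ they are disjoint and lie in $X$, and in each of them $\dist(\cdot,S)$ is the distance from the axis. Let $w$ be given by Lemma \ref{fill} in these cylinders, and let $w=v$ elsewhere. Set
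\[
u_\e:=\min\{1,\dist(\cdot,S)/\e\}\,w.
\]

In the $\e$-neighbourhood of $S$ we have $w=v$, so $|\nabla u_\e|\le C_T/\e$ and the energy there is at most $C_T$. The region where $\dist(\cdot,S)\ge r_2$ contributes at most $C_T\log|\log\e|$. Any other point of $\Omega$ outside the cylinders has its nearest point of $S$ within $\delta$ of a vertex. These points contribute at most $C_T\delta|\log\e|+C_T$. The cylinders are estimated by \eqref{stack}.

Letting $\e\to0$, $R\to\infty$ and $\delta\to0$, a diagonal argument gives the energy bound in \eqref{upper}. Since $u_\e=v$ outside the $r_2$-neighbourhood of $S$, we also have $h^{u_\e}\to h^T$.

\subsection{Proof of the main result}

Statement (ii) has been proved. Statement (iii) follows from \eqref{upper}, \eqref{F0} and (ii) by a diagonal argument.

For (i), fix $n$ and $\eta$, and take $\gamma=1/2$ and the smallest mesh $s$. Integrate Lemma \ref{grid} over the shape of the graph and use \eqref{length}. We can then choose $a$ so that the grid map $v_\e$ satisfies
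\[
\H^1(\Gamma)\le CL,\qquad|\{x\in\omega^n:[v_\e]_{K(x)}\ne h_n^{u_\e}(x)\}|\le C_nLs.
\]
For small $\zeta\in\R^{3n}$, the linear homotopy from $K(x)$ to $K(x+\zeta)$ has area at most $C_n|\zeta|$. By \eqref{area},
\[
|\{x\in\omega^n:[v_\e]_{K(x+\zeta)}\ne[v_\e]_{K(x)}\}|\le C_nL|\zeta|.
\]
These functions take finitely many values. By the Fr\'echet--Kolmogorov theorem, they are precompact for the convergence in measure on $\omega^n$. Since $s\to0$, the same holds for $h_n^{u_\e}$. A diagonal argument in $n$ and $\eta$ concludes the proof. \qed

\section{Application to liquid crystals}

In this section we assume in addition that $f$ is frame-indifferent:

\smallbreak
(P4) $SO(3)$ acts linearly and continuously on $\R^\nu$, preserves $\N$, and $f(O\cdot z,(O\cdot\xi)O^T)=f(z,\xi)$ for all $O\in SO(3)$, where the action on $\xi$ is column by column.

\smallbreak\noindent
The map $u\mapsto O\cdot u(O^Tx)$ preserves the elastic energy. It also preserves the class, because $SO(3)$ is connected. Hence $\psi(\sigma,\tau)=\psi(\sigma)=\psi(\sigma^{-1})$. Viewing classes as subsets of $G$, we put
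\[
|\sigma|_f:=\min\bigl\{\psi(\sigma_1)+\dots+\psi(\sigma_k):k\ge1,\ \sigma\subseteq\sigma_1\cdots\sigma_k\bigr\},\qquad|*|_f:=0.
\]
Since $K(x)$ is a triangle when $n=3$, we may define
\[
J_t(h):=\frac{16}{\pi^3t^8}\int_{\{x\in\Omega^3:\ |x_2-x_1|<t,\ |x_3-x_1|<t\}}|h_3(x)|_f\,dx.
\]

\begin{theorem}\label{frame}
Assume {\rm(P1)--(P4)}. If $F_0(h)<\infty$, then
\[
F_0(h)=\sup_{t>0}J_t(h).
\]
In particular, every polyhedral configuration $T=(S,v)$ satisfies
\[
F_0(h^T)=\int_{S\cap\Omega}|\sigma|_f\,d\H^1.
\]
\end{theorem}

For the Landau--de Gennes model, $\R^\nu$ is the space of traceless symmetric matrices $Q$, and
\[
f=L_1\partial_kQ_{ij}\partial_kQ_{ij}+L_2\partial_jQ_{ij}\partial_kQ_{ik}+L_3\partial_kQ_{ij}\partial_jQ_{ik}.
\]
Both theorems apply whenever this form is positive definite. In the uniaxial case $G=\Z_2$, and on polyhedral configurations the limit is a constant times the length of the non-trivial defects. In the biaxial case $G=\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}$, and the weights are
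\[
|\mathbf i|_f=\min\{\psi(\mathbf i),\psi(\mathbf j)+\psi(\mathbf k)\}\ \text{ (and cyclically)},\qquad|-1|_f=\min\{\psi(-1),2\psi(\mathbf i),2\psi(\mathbf j),2\psi(\mathbf k)\}.
\]
For $f=\frac12|\xi|^2$, the bounds \eqref{bounds} give $\psi(\sigma)=\len(\sigma)^2/4\pi$, in agreement with \cite{CO,MRVS}.

\subsection{Some auxiliary results}

Let $\Delta(\xi,\zeta)$ be the triangle with vertices $0,\xi,\zeta$. The translates of $\Delta(\xi,\zeta)$ that are crossed by a unit segment of direction $\tau$ have measure $\frac12|\tau\cdot(\xi\times\zeta)|$. In cylindrical coordinates around $\tau$ we find
\begin{equation}\label{crofton}
\int_{B(0,t)}\int_{B(0,t)}\frac12|\tau\cdot(\xi\times\zeta)|\,d\xi\,d\zeta=\frac12\cdot\frac2\pi\Bigl(\frac{\pi^2t^4}4\Bigr)^2=\frac{\pi^3t^8}{16}.
\end{equation}

\begin{lemma}\label{split}
Every polyhedral configuration satisfies $F_0(h^T)\le\int_{S\cap\overline\Omega}|\sigma|_f\,d\H^1$.
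\end{lemma}

\begin{proof}
Consider a segment of $S$ with class $\sigma$, shortened near the vertices, and take $\sigma_1,\dots,\sigma_k$ realizing $|\sigma|_f$. Enclose the segment in a prism $\square\times[0,\lambda]$, where $\square$ is a square of small side $\delta$. Since $\sigma\subseteq\sigma_1\cdots\sigma_k$, the restriction of $v$ to $\partial\square\times\{0\}$ extends to a map $v_0$ on $\square$ minus $k$ points, with classes $\sigma_1,\dots,\sigma_k$ around these points.

Redefine $v$ in the prism as follows. Put $v_0(2x')$ at the points $(x',z)$ with $x'\in\frac12\square$. Put $v(x',\mu z)$ at the points $(\frac{1+\mu}2x',z)$ with $x'\in\partial\square$ and $\mu\in[0,1]$. In the two cubes of side $\delta$ attached to the ends of the prism, use the radial extension of the boundary values.

The segment is thus replaced by $k$ parallel ones, and the cubes add a length at most $C\delta$. We do this along all the segments and let $\delta$ and the shortening tend to $0$. The resulting configurations converge to $T$, and the claim follows.
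\end{proof}

\subsection{Bound from below}

Let $T$ be polyhedral. The class of $v$ on the boundary of a generic triangle is contained in the product of the classes, or their inverses, of the segments that cross it. Hence \eqref{crofton} gives
\[
J_t(h^T)\le\int_{S\cap\Omega}|\sigma|_f\,d\H^1\le\Psi(T).
\]
Keeping only the triangles that cross exactly one segment, we see that $J_t(h^T)$ converges to the integral in the middle as $t\to0$. Since $J_t$ is continuous with respect to $d$, we get $J_t\le F_0$ for every $t$. It remains to prove that $F_0\le\sup_tJ_t$.

\subsection{Bound from above}

Let $F_0(h)<\infty$, and take $u_\e$ as in Theorem \ref{main}(iii). Apply Proposition \ref{straight} with $\gamma=1/2$, this time with $B$ independent of $\e$. Fix a block, and recall that $t=r/(8R)$.

Let $I\in\P$ and $\xi,\zeta\in B(0,t)$. Suppose that $\Delta(\xi,\zeta)+y$ is crossed by the axis of $\C_I$ at distance more than $2t$ from its ends, and that its boundary misses the inner cylinder. Then this boundary lies in $\C_I$ and winds once around the axis, so $v$ has class $\sigma_I^{\pm1}$ on it. The measure of such $y$ is at least
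\[
\tfrac12|\tau_I\cdot(\xi\times\zeta)|\,(\lambda_I-4t)-Ctr^2R^{-2}.
\]
Different arcs give disjoint sets of $y$. By Lemma \ref{grid}, replacing $v$ by $u_\e$ changes the class only on a set of $y$ of expected measure at most $CLst$. Integrating in $\xi,\zeta$ and using \eqref{crofton}, we obtain
\[
\E\sum_{I\in\P}|q_I-p_I|\,|\sigma_I|_f\le J_t(h^{u_\e})+CL\bigl(R^{-1/2}+R\,2^{-\sqrt N}\bigr).
\]

The functional $F^\kappa$ is $\kappa$-Lipschitz and not larger than $F_0$. So Lemma \ref{split} and Proposition \ref{straight} give
\[
F^\kappa(h)\le\frac1{1-\eta}\Bigl\langle\sum_{I\in\P}|q_I-p_I|\,|\sigma_I|_f+Ce\Bigr\rangle+\kappa\,\varpi(L\eta+L2^{-\sqrt N})+\kappa\,d(h^{u_\e},h).
\]
Only finitely many values of $t$ occur, and $J_t(h^{u_\e})\to J_t(h)$ for each of them. Let $\e\to0$, $B\to\infty$, $N\to\infty$, $R\to\infty$, $\eta\to0$ and $\kappa\to\infty$, in this order. We obtain $F_0(h)\le\sup_tJ_t(h)$, which completes the proof of Theorem \ref{frame}. \qed

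\end{document}
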